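# The ADM mass bounds the Hawking mass in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the ADM mass of an asymptotically flat manifold of nonnegative scalar curvature is at least the Hawking mass of any outer-minimizing boundary. There is no restriction on the dimension, the topology or the number of boundary components. We deduce that Huisken's isoperimetric mass equals the ADM mass in every dimension. The proof uses the harmonic conformal method of Bray and Jauregui in place of inverse mean curvature flow.

## 1. Introduction

Call $(M^n,g)$, $n\ge3$, *admissible* if it is smooth, connected and complete, has scalar curvature $R\ge0$ and compact boundary $\Sigma$, and has exactly one end, which is asymptotically flat. The last condition means $g-\delta=O_2(|x|^{-\tau})$ and $R=O(|x|^{-\tau'})$, with $\tau>\frac{n-2}2$ and $\tau'>n$. The boundary is nonempty unless stated otherwise. Let $m$ be the ADM mass.

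**All areas, perimeters, volumes and integrals are divided by the area of the unit $(n-1)$-sphere.** Integrals without a domain are over $\Sigma$. We write $|\Sigma|$ for area and $h=H/(n-1)$ for the normalized mean curvature with respect to the normal pointing to infinity. Thus the unit sphere in $\mathbb R^n$ has $|\Sigma|=h=1$.

Let $A=A(g)$ be the infimum of the areas of hypersurfaces enclosing $\Sigma$, and call $d=|\Sigma|-A$ the *defect*. The boundary is *outer-minimizing* if $d=0$, and *strictly* so if it is the only minimizer. The Hawking mass is
$$m_H(\Sigma)=\frac12\Big(r^{n-2}-r\int h^2\Big),\qquad r=|\Sigma|^{1/(n-1)}.$$
For $n=3$, in ordinary units, this is $\sqrt{\mathrm{Area}/16\pi}\,\big(1-\frac1{16\pi}\int H^2dA\big)$.

**Theorem A.** *If $(M,g)$ is admissible and $\Sigma$ is outer-minimizing, then*
$$m\ge m_H(\Sigma).$$
*If $\Sigma$ is strictly outer-minimizing, equality holds exactly when $(M,g)$ is the exterior of a rotationally symmetric sphere in a Schwarzschild manifold of mass $m\in\mathbb R$.*

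Call a continuous function $\rho>0$ on $\Sigma$ a *weight* if $\int\rho^{n-1}\le1$. The inequality above is the case $\rho\equiv1/r$ of a stronger one.

**Theorem B.** *For every admissible $(M,g)$ and every weight $\rho$,*
$$2m\ \ge\ \int\Big(\rho-\frac{h_+^2}{\rho}\Big)-d\,\max\rho .$$

For a bounded region $\Omega$ enclosing $\Sigma$, with perimeter $P(\Omega)=r^{n-1}$, put $m_{\rm iso}(\Omega)=2r^{-2}(\operatorname{vol}\Omega-r^n/n)$. Huisken's isoperimetric mass $m_{\rm iso}$ is the supremum of $\limsup m_{\rm iso}(\Omega_i)$ over all exhaustions ([H]; see [J] for $n>3$). Let $\mathcal V(r)$ be the supremum of the volumes of such regions with $P(\Omega)\le r^{n-1}$.

**Theorem C.** *Let $(M,g)$ be admissible with empty or minimal boundary. For $r\ge r_1>(2m)^{1/(n-2)}$,*
$$\mathcal V(r)-\mathcal V(r_1)\le\int_{r_1}^r\frac{s^{n-1}\,ds}{\sqrt{1-2ms^{2-n}}},$$
*where the right side is an ordinary integral, equal to the corresponding Schwarzschild volume. Moreover $m_{\rm iso}=m$.*

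### Previous results

* Huisken and Ilmanen [HI] proved $m\ge m_H$ for $n=3$ and connected $\Sigma$, under hypotheses on $M$ that keep inverse mean curvature flow connected. Their proof uses Gauss–Bonnet. See [Mc] on the restriction to dimension three, and [JL, §4] on the lack of such a bound for disconnected surfaces.
* The case $h\equiv0$ is the Riemannian Penrose inequality, due to [HI], Bray [B], Bray–Lee [BL] for $n\le7$, and Bi–Zhu [BZ] for all $n$.
* For non-minimal boundaries and $n\le7$, McCormick and Miao [MM] proved a different bound, which requires a positive lower bound on the intrinsic scalar curvature of $\Sigma$. Hirsch and Miao [HM] bounded the mass under a pointwise comparison of $H$ with the gradient of the capacitary potential.
* The identity $m_{\rm iso}=m$ was known for $n=3$ ([H], [JL], [CESY]). In higher dimensions, coordinate balls give $m_{\rm iso}\ge m$ ([FST], [GH]). Eichmair and Metzger [EM] determined the large isoperimetric regions of metrics asymptotic to Schwarzschild with positive mass.

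To my knowledge, Theorem A for non-minimal $\Sigma$ is new for every $n\ge4$, and for $n=3$ when $\Sigma$ is disconnected. Theorem B is new in every dimension, and Theorem C is new for $n\ge4$. Section 9 also obtains the zero area singularity inequality of [BJ] without the conjecture assumed there.

### Method

Bray and Jauregui [BJ] proposed turning an arbitrary boundary into a horizon by a harmonic conformal change, applying the Penrose inequality, and estimating the change of mass by Hölder's inequality. This needs their "conformal conjecture" (see [K] for partial progress). We replace the conjecture by a fixed point argument in Lemma 3.

One such conformal change gives only a non-sharp bound. However, if the sharp bound fails, it also gives a test function of small Dirichlet energy. From this function we construct a conformal deformation that lowers the mean curvature at a definite rate while the sharp bound continues to fail. We iterate in discrete time, as in [B]. After a fixed time the boundary is almost minimal, and the non-sharp bound gives a contradiction.

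## 2. Preliminaries

### Harmonic conformal changes

Put $q=\frac{2(n-1)}{n-2}$, so that $\frac2q+\frac1{n-1}=1$. Extend a function $w$ on $\Sigma$ to the harmonic function on $M$ that tends to $0$ at infinity, and set
$$\Lambda w=-\frac{\partial_\nu w}{n-2},\qquad E(w)=\int w\Lambda w=\frac1{n-2}\int_M|\nabla w|^2 .$$
The operator $\Lambda$ is positive, self-adjoint and elliptic of order one. The capacity of $\Sigma$ is $c=E(1)$, the energy of the constant boundary value $1$. For $v>0$, the inequality $\nabla v\cdot\nabla(\zeta^2/v)\le|\nabla\zeta|^2$ gives Picone's inequality
$$\int\zeta^2\,\frac{\Lambda v}{v}\le E(\zeta).\tag{1}$$

If $U=1+w>0$ is smooth, then $g_U=U^{4/(n-2)}g$ is admissible. Its area element is $U^q$ times that of $g$, and
$$m_U=m+2\int\Lambda w,\qquad c_U=c+\int\Lambda w,\qquad h_U=U^{1-q}(hU-2\Lambda w).\tag{2}$$
If $\rho$ is a weight for $g$, then $\rho U^{2-q}$ is a weight for $g_U$.

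We use two known theorems about admissible manifolds.

**(Cap)** *If $h\le0$, then $m\ge c$. Equality holds only for the exterior of a rotationally symmetric sphere in a Schwarzschild manifold.* See [B] and [HM, Theorem 1.5].

**(Pen)** *If $h<0$, then $2m\ge A^{2/q}$. If $\Sigma$ is minimal and strictly outer-minimizing and $2m=|\Sigma|^{2/q}$, then $(M,g)$ is a Schwarzschild manifold outside its horizon.* See [BL, Theorem 1.4] and [BZ]. For the first statement, apply those results to the outermost area-minimizing enclosure, which is disjoint from $\Sigma$ because $h<0$.

For $n\le7$ both are published results. For $n\ge8$ we rely on the preprint [BZ], which allows singular horizons, and on the positive mass theorem in all dimensions ([SY], [BW]).

### Enclosures

Attach a collar $\Sigma\times(-1,0]$ to $M$ and extend $g$ smoothly. An *enclosure* is a bounded set $\Omega$ of finite perimeter that contains the collar. Its volume is that of $\Omega\cap M$. We have $A=\inf P(\Omega)$, and asymptotic flatness gives $\operatorname{vol}\Omega\le CP(\Omega)^{n/(n-1)}$.

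A *cut* is a smooth hypersurface in the interior of $M$ bounding an enclosure with connected complement. Its exterior is admissible, with the same mass, and with $A$ and $c$ at least as large as those of $M$.

Let $\lambda$ be a smooth function. A *bubble of curvature $\lambda$* is an enclosure $\Omega$ such that:

* $P(\Omega)\le P(\Omega')+C\operatorname{vol}(\Omega\triangle\Omega')$ for some $C$ and all enclosures $\Omega'$;
* its boundary has weak mean curvature $h=\lambda$ away from $\Sigma$.

Since $\Sigma$ is smooth, a bubble is a local almost-minimizer of perimeter even without the obstacle, and standard regularity theory applies [Ma]. We take $\Omega$ closed. Its singular set has zero area, and its regular boundary is smooth away from $\Sigma$. A boundary point touched by a ball from outside is regular, since its tangent cone lies in a half-space.

Let $O$ be the unbounded component of the complement of $\Omega$. We call $S=\partial O$ the *outer boundary* and $\Gamma=S\cap\Sigma$ the *contact set*. Note that $A\le|S|\le P(\Omega)$.

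Now let $U$ be continuous with $1\le U\le K$, and let $0\le\eta\le1$. An *$\eta$-minimizer* is an enclosure minimizing $P_U+\eta\operatorname{vol}_U$, where subscripts refer to $g_U$. Comparison with $\Omega\cup B_r$ and $\Omega\setminus B_r$ gives the usual density estimates. Hence minimizers exist, lie in a fixed bounded set, and satisfy
$$\operatorname{vol}(B_r(x)\setminus\Omega)\ge c_0r^n\quad(x\in\partial\Omega,\ r\le r_0),\qquad P_U(\Omega)\le A(g_U)+C\eta.\tag{3}$$
The constants depend only on $g$ and $K$. Unions and limits of minimizers are minimizers, so there is a largest one. For smooth $U$ it is a bubble for $g_U$ of curvature $-\eta/(n-1)$. We call its outer boundary the *$\eta$-hull* of $g_U$.

**Lemma 1.** *Let $U$ be smooth with $1\le U^q\le2$, and let $\Omega$ be a $0$-minimizer. Then*
$$|\Sigma|_U-A(g_U)\le2d+\int_{\Omega\cap M}|\nabla U^q|.$$

*Proof.* Put $\phi=U^q$. For almost every $t$, the union of the collar and $\Omega\cap\{\phi>t\}$ is an enclosure, so its $g$-perimeter is at least $|\Sigma|-d$. Therefore
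$$|\Sigma\cap\{\phi>t\}|\le|\partial\Omega\cap\{\phi>t\}|+|\Omega\cap M\cap\{\phi=t\}|+d.$$
Integrate over $0<t<2$ and use the coarea formula. ∎

## 3. Smoothing

The next lemma is a version of Gromov's mean-convex smoothing [G], with control of area.

**Lemma 2.** *Let $S=\partial O$ be the outer boundary of a bubble of curvature $\lambda$. Let $b$ be a continuous function with $b>\lambda$ on $S$ and $b>h_\Sigma$ on $\Gamma$. Then there are cuts with $h<b$, whose exteriors lie in $O$, which lie in shrinking neighbourhoods of $S$, and whose area measures converge weakly to that of $S$.*

*Proof.* Let $\ell$ be the distance to the complement of $O$. For small $s>0$ let $Z=\{s^2\le\ell\le s\}$. A nearest point $y\in S$ to a point $x\in Z$ either lies in $\Gamma$ or is a smooth point of $S\setminus\Sigma$. The Riccati inequality along normal geodesics therefore gives
$$\operatorname{vol}Z\le(1+Cs)\,s\,|S|.\tag{4}$$

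Bend $\Sigma$ or $S$, respectively, slightly inward at $y$. The distance to the bent piece is smooth near $x$, is at least $\ell$, and equals $\ell$ at $x$. By the Riccati inequality its level set has $h<b$ at $x$, provided $s$ is small, uniformly in $x$. Add $\operatorname{dist}(x,\cdot)^4$, extend by a function larger than $\ell$, and subtract a small constant. This gives a smooth function $f_x$ such that:

* $f_x(x)<\ell(x)$, and $f_x>\ell-s^2$ on $Z$;
* at points of $Z$ where $f_x\le\ell$, we have $0<|\nabla f_x|<1+s$, and the level set of $f_x$ has $h<b$.

Choose finitely many of these functions, $f_k$, with $f=\min_k f_k<\ell$ on $Z$. Add small generic constants to them. By Sard's theorem, almost every $t\in(s^2,s-s^2)$ then has this property: at each point, the gradients of those $f_k$ that equal $t$ are linearly independent.

Put $F_\mu=-\mu^{-1}\log\sum e^{-\mu f_k}$ and $p_k=e^{-\mu f_k}/\sum e^{-\mu f_i}$. Then $F_\mu\to f$ uniformly as $\mu\to\infty$, and
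$$\nabla F_\mu=\sum p_k\nabla f_k,\qquad\nabla^2F_\mu=\sum p_k\nabla^2f_k-\mu\sum p_k(\nabla f_k-\nabla F_\mu)^{\otimes2}.$$

For $t$ as above and large $\mu$, we claim that $Z\cap\{F_\mu=t\}$ is a smooth closed hypersurface with $h<b$. Take points $x_\mu$ on it with $\mu\to\infty$. Pass to a subsequence along which $x_\mu\to x$ and all $p_k(x_\mu)$ converge. Only indices with $f_k(x)=f(x)=t$ have positive limiting $p_k$, so $\nabla F_\mu(x_\mu)$ has a nonzero limit. There are two cases.

* If one index has positive limit, the mean curvatures have upper limit less than $b(x)$, because the last Hessian term is nonpositive.
* If several do, linear independence makes the tangential trace of the last term tend to $-\infty$.

This proves the claim.

For large $\mu$ we also have $|\nabla F_\mu|\le1+2s$ on $Z$. By (4), the coarea formula and Fatou's lemma, one of these hypersurfaces has area at most $(1+Cs)|S|$. Keep only the components that bound the unbounded complementary region. This is a cut. As $s\to0$, the enclosed sets converge in $L^1$ to the complement of $O$. Lower semicontinuity of perimeter and the upper bound on area give convergence of the measures. ∎

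## 4. A substitute for the conformal conjecture

We prescribe the flux of a conformal factor only where minimizing enclosures touch $\Sigma$. Minimizers need not be unique, so we average over them.

**Lemma 3.** *Let $F:\Sigma\times[1,\infty)\to[0,\infty)$ be continuous, with $F(x,z)\le C_0z$. There is a constant $C$ such that for every $\varepsilon\in(0,1)$ there are $\eta>0$ and smooth functions $0\le w\le C$ and $0\le\theta\le1$ on $\Sigma$ with the following properties. Write $U=1+w$ and $F(U)=F(\cdot,U)$, and let $S$ be the $\eta$-hull of $g_U$, with contact set $\Gamma$. Then:*

(a) $\theta F(U)\le2\Lambda w\le\theta F(U)+\varepsilon$;

(b) $\theta=1$ *and* $2\Lambda w>F(U)$ *on* $\Gamma$;

(c) $A(g)+\int\theta(U^q-1)-\varepsilon\le A(g_U)\le|S|_U\le A(g_U)+\varepsilon$.

*Proof.* We first treat $\min(F,K)$ for a fixed $K$. Choose a smooth $\tilde F$ with $\min(F,K)<\tilde F<\min(F,K)+\varepsilon$. Let
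$$\mathcal K=\{f\in L^\infty(\Sigma):0\le f\le K+1\},$$
with the weak-* topology. For $f\in\mathcal K$, solve $2\Lambda w_f=f$ and put $U_f=1+w_f\ge1$. By elliptic estimates, $f\mapsto U_f$ is continuous for uniform convergence on $M$. In particular the $U_f$ form a compact family, and (3) holds uniformly.

*Step 1: smoothed contact sets.* Fix smooth $\psi,\chi:[0,\infty)\to[0,1]$ with $\psi=1$ on $[0,1]$, $\psi=0$ on $[2,\infty)$, $\chi(0)=0$ and $\chi=1$ on $[c_0,\infty)$. For small $r$ and a minimizer $\Omega$, define
$$\theta_\Omega(x)=\chi\Big(r^{-n}\int_{M\setminus\Omega}\psi\big(\operatorname{dist}(x,y)/r\big)\,dy\Big),\qquad x\in\Sigma.$$
By (3), $\theta_\Omega=1$ on $\Sigma\cap\partial\Omega$. It vanishes at distance greater than $2r$ from $\partial\Omega$. For fixed $r$, these functions are bounded in every $C^k$ and depend continuously on $\Omega$ in $L^1$.

We claim that, for small $r$, every $\eta$-minimizer for every $U=U_f$ and $\eta\le1$ satisfies
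$$P_U(\Omega)\ge A(g)+\int\theta_\Omega(U^q-1)-\varepsilon/2.\tag{5}$$
Otherwise take counterexamples with $r_j\to0$, $U_j\to U$ uniformly and $\Omega_j\to\Omega$ in $L^1$. Suppose $\limsup\theta_{\Omega_j}(x)>0$. By (3), the complement of $\Omega$ has positive lower density at $x$. So does $\Omega$, which contains the collar. By Federer's theorem, almost every such $x$ lies in the reduced boundary $\partial^*\Omega$. Fatou's lemma and lower semicontinuity give
$$\limsup\int\theta_{\Omega_j}(U_j^q-1)\le\int_{\partial^*\Omega}(U^q-1)\le\liminf\big(P_{U_j}(\Omega_j)-P(\Omega_j)\big).$$
Since $P(\Omega_j)\ge A(g)$, this is a contradiction. Fix such an $r$, and fix $\eta>0$ with $C\eta\le\varepsilon/2$ in (3).

*Step 2: the fixed point.* Let $\Theta(f)$ be the closed convex hull in $C^0(\Sigma)$ of the functions $\theta_\Omega$, where $\Omega$ ranges over the $\eta$-minimizers for $U_f$. It is a nonempty compact convex set of smooth functions. Limits of minimizers are minimizers, so the map $f\mapsto\tilde F(U_f)\,\Theta(f)\subset\mathcal K$ has closed graph. The Kakutani–Fan–Glicksberg theorem gives
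$$f=\theta\,\tilde F(U_f),\qquad\theta\in\Theta(f).$$
By elliptic regularity, $w=w_f$ is smooth.

For the truncated $F$, property (a) is now clear. A point of $\Gamma$ lies on the boundary of the largest minimizer, hence on the boundary of every minimizer. This gives (b). Averaging (5) and using (3) gives (c).

*Step 3: removing the truncation.* In this step, constants are independent of $K$ and $\varepsilon$. Let $a=\int\Lambda w$. On a fixed large coordinate sphere, $\min w\le Ca$ by comparison with the capacitary potential of that sphere. Harnack's inequality and the maximum principle then give $w\le Ca|x|^{2-n}$ outside it.

Comparison with a sphere of radius $C(1+a)^{1/(n-2)}$ shows that $A(g_U)\le C(1+a)^{q/2}$. By (c), the same bound holds for $\int\theta U^q$. Since $f\le C_0\theta U+1$,
$$2a=\int f\le C\|f\|_{L^q}\le C(1+a)^{1/2}.$$
Thus $a$ and $\|f\|_{L^q}$ are bounded. Now $0\le f\le C(1+w)$, and $\Lambda^{-1}$ maps $L^p(\Sigma)$ to $W^{1,p}(\Sigma)$ for $1<p<\infty$. Finitely many applications of the Sobolev embedding give $w\le C$. If $K>C_0(1+C)$, the truncation has no effect. ∎

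## 5. States

A *state* is an admissible $(M,g)$ together with smooth functions $\rho,V$ on $\Sigma$ such that
$$\rho\text{ is a weight},\qquad\rho\le1,\qquad0\le V<1,\qquad h\le\rho V.$$
Set
$$L=\int\rho,\qquad D=2m-\int\rho(1-V^2),\qquad\beta=\|\rho V\|_{L^{n-1}}\le\max V.$$
The model is a Schwarzschild sphere, with $\rho=1/r$ and $V$ the static potential. There $D=0$.

**Lemma 4.** *Consider a state with $V\le\alpha<1$. Let $\gamma>0$ satisfy $d^{2/q}\le\gamma$, and put $\mathfrak m=2m+\gamma$.*

(i) *We have $\mathfrak m\ge\frac{1-\beta}{1+\beta}L$.*

(ii) *If $D\le-2\gamma$, there is a smooth $\zeta$ on $\Sigma$ with*
$$1\le\zeta\le\exp\frac{2\mathfrak m}{(1-\alpha)\gamma},\qquad2E(\zeta)\le\int\rho(1+V)\zeta^2\le\frac{5\mathfrak m}{1-\alpha}.$$

*Proof.* Apply Lemma 3 with $F=\rho Vz$. By (b) and (2), $h_U<0$ on $\Gamma$. Since $\eta>0$, Lemma 2 with $b=0$ gives a cut with negative mean curvature in $g_U$. Applying (Cap) and (Pen) outside it gives $m_U\ge c_U$ and $2m_U\ge A(g_U)^{2/q}$.

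Let $\varepsilon\to0$. Along a subsequence, $w$ converges uniformly and weakly in $H^1(\Sigma)$, and $\theta$ converges weak-*. With $a=\int\Lambda w\ge0$, the limits satisfy
$$2\Lambda w=\theta\rho VU,\qquad c\le m+a,\qquad\Big(A+\int\theta(U^q-1)\Big)^{2/q}\le2m+4a.$$
Put $N=\mathfrak m+4a$. Since $A=|\Sigma|-d$, the last inequality gives $\big(\int(\theta U^q+1-\theta)\big)^{2/q}\le N$. By Hölder's inequality,
$$L\le N,\qquad Q:=\int\theta\rho VU^2\le\beta N.$$

*Proof of (i).* We have $Q=2\int U\Lambda w=2a+2E(w)$. Cauchy–Schwarz for $E$ gives
$$a^2\le c\,E(w)\le(N/2-a)(Q/2-a).$$
Hence $2a\le NQ/(N+Q)\le N\beta/(1+\beta)$, and so $\mathfrak m=N-4a\ge\frac{1-\beta}{1+\beta}N$. This proves (i). It also shows that $N\le2\mathfrak m/(1-\alpha)$.

*Proof of (ii).* For $k\ge1$ let
$$U_k=\min(U,k),\qquad w_k=U_k-1,\qquad\zeta_k=\sqrt{1+w_k^2}\in[1,k].$$
By the Dirichlet principle, $E(\zeta_k)\le c+E(w_k)$ and $E(w_k)\le\int w_k\Lambda w$. Therefore
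$$2E(\zeta_k)\le\mathfrak m+\int\theta\rho V\,UU_k\le\mathfrak m+Q<2N.\tag{6}$$
Now use $UU_k=U_k^2+k(U-k)_+$ and the identity
$$(1+V)(1+z^2)-V(1+z)^2=1-V^2+(z-V)^2.\tag{7}$$
The first inequality in (6) becomes
$$2E(\zeta_k)\le\int\rho(1+V)\zeta_k^2+D+\gamma+G(k),\qquad G(k)=\int\theta\rho V\,k(U-k)_+ .$$
Since $\int_1^\infty G(k)\,dk/k\le Q/2\le N/2$, some $k\le e^{N/\gamma}$ has $G(k)\le\gamma/2$. For this $k$,
$$2E(\zeta_k)<\int\rho(1+V)\zeta_k^2.$$
If the right side exceeds $2N$, decrease $k$ until it equals $2N$. This is possible because its value at $k=1$ is less than $2L\le2N$. The strict inequality then still holds, by (6). Finally, mollify $\zeta_k$. ∎

The next lemma produces a new state after a conformal change.

**Lemma 5.** *Let $(M,g)$ be admissible with a weight $\rho\le1$. Let $U=1+w\ge1$ be smooth and harmonic, and let $S$ be an $\eta$-hull of $g_U$, with contact set $\Gamma$. Suppose that $u\ge1$ and $0\le W<\alpha<1$ are continuous on $\Sigma$, that $e\ge0$, and that*
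$$u=U\ \text{ and }\ hU-2\Lambda w\le\rho UW\ \text{ on }\Gamma,\qquad|S|_U\ge\int u^q-e.$$
*Fix $t\ge0$. Then there is a state on the exterior of a cut $\Sigma'$ of $(M,g_U)$, lying outside $S$, with $V'<\alpha$, for which the following hold up to arbitrarily small errors:*
$$|\Sigma'|\le|S|_U,\qquad d'\le|S|_U-A(g_U),\qquad L'\ge\int\rho u^2-e,$$
$$\int_{\Sigma'}\rho'V'^2\le\int_\Gamma\rho U^2W^2,\qquad\int_{\Sigma'}\rho'^{\,n-1}(V'-t)_+\le\int\rho^{n-1}(W-t)_+ .$$
*Primed quantities are computed in $g_U$.*

*Proof.* Put $B=\int_{\Sigma\setminus\Gamma}u^q$ and $B'=|S\setminus\Gamma|_U\ge B-e$. Let
$$\kappa=\frac1{\max(B,B')}\int_{\Sigma\setminus\Gamma}\rho u^2,$$
with $\kappa=0$ if $B=0$. Then $\kappa\le1$ and $\kappa B'\ge\int_{\Sigma\setminus\Gamma}\rho u^2-e$. Hölder's inequality gives $\kappa^{n-1}B'\le\int_{\Sigma\setminus\Gamma}\rho^{n-1}$.

Define $(\rho_*,V_*)=(\rho U^{2-q},W)$ on $\Gamma$ and $(\rho_*,V_*)=(\kappa,0)$ on $S\setminus\Gamma$. With respect to $g_U$-area on $S$, these functions satisfy $\int_S\rho_*^{n-1}\le1$ and the three required integral bounds. Also $h_U\le\rho_*V_*$ on $\Gamma$.

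Since $\Gamma$ is closed, we can approximate them in $L^1(S)$ by smooth positive ambient functions $\rho'\le1$ and $V'<\alpha$, with $\int_S\rho'^{\,n-1}<1$ and $\rho'V'>h_U$ on $\Gamma$. To do so, first raise $V_*$ slightly, then interpolate in a thin neighbourhood of $\Gamma$, and finally scale down the weight slightly and mollify. Now apply Lemma 2 with $b=\rho'V'$. ∎

## 6. Proof of Theorem B

By scaling, assume $\max\rho=1$. Suppose the theorem fails, so that
$$2m+d-\int(\rho-h_+^2/\rho)=-6\gamma<0.$$

### Step 1: an initial state

Choose $0<\alpha_0<\alpha<1$ with $(1-\alpha_0)^2\int\rho\le\gamma$. Apply Lemma 3 with $F=(h_+z-\alpha_0\rho)_+$, and put
$$W=\min(h_+/\rho,\ \alpha_0/U),\qquad u=(\theta U^q+1-\theta)^{1/q}.$$
Then $\rho UW=h_+U-F(U)$, so Lemma 5 applies with $e=d+\varepsilon$. Also $u^2\ge\theta U^2+1-\theta$. Using (2), we obtain a state with $V'<\alpha$, $d'\le2\varepsilon$ and
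$$D'\le2m+d+\int\Big[\theta\big(2F(U)+\rho U^2(W^2-1)\big)-(1-\theta)\rho\Big]+C\varepsilon.$$

We claim that
$$2F(U)+\rho U^2(W^2-1)\le h_+^2/\rho-\rho+(1-\alpha_0)^2\rho.$$
Where $F(U)>0$, the left side equals $2h_+U-\rho U^2-2\alpha_0\rho+\alpha_0^2\rho$, and $2h_+U-\rho U^2\le h_+^2/\rho$. Where $F(U)=0$, we have $W=h_+/\rho<1$, and the claim follows from $U\ge1$.

The right side of the claim is also at least $-\rho$. Hence $D'\le-5\gamma+C\varepsilon$. Taking $\varepsilon$ small, we obtain a state $X_0$, on a manifold $(M_0,g_0)$, with
$$V_0<\alpha,\qquad D_0\le-4\gamma,\qquad d_0^{2/q}\le\gamma,\qquad4d_0\le\gamma.$$

### Step 2: constants

By Lemma 4(i), $\mathfrak m_0=2m_0+\gamma>0$. Set
$$\bar L=\frac{2\mathfrak m_0}{1-\alpha}\exp\frac{10}{(1-\alpha)^2},\qquad K=e^{\bar L/\gamma}.$$
Fix a new $\varepsilon>0$ so small that
$$2K^2\varepsilon\le\min\Big(1,\frac\gamma{2\bar L}\Big),\qquad2\bar L\,\big(\varepsilon(\bar L+\gamma)\big)^{1/(n-1)}<\gamma.\tag{8}$$
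Let $J$ be a large integer and $\delta=\alpha/J$. From now on, constants $C$ may depend on everything fixed so far, but not on $J$ or on the step $j$.

We construct states $X_1,\dots,X_J$ on nested manifolds $(M_j,g_j)$. They will satisfy
$$V_j<\alpha,\qquad d_j\le\delta^2,\qquad\mathfrak m_j\le\mathfrak m_0\exp\frac{10j\delta}{(1-\alpha)^2},\qquad D_j\le-2\gamma.\tag{9}$$
For large $J$, the first three conditions imply $L_j\le\bar L$, by Lemma 4(i). We measure progress by
$$Y_j=\int_{\Sigma_j}\rho_j^{n-1}(V_j-\alpha+j\delta)_+,\qquad Y_0=0.$$

### Step 3: one deformation

Suppose $X_j$ is given, with $j<J$, and drop the index. Take $\zeta\in[1,K]$ from Lemma 4(ii) and put
$$\sigma=\rho\,\frac{1+V}{1-V}\,\zeta^2,\qquad\text{so that}\quad\rho\le\sigma\le C\rho,\quad\int\sigma\le\frac{5\mathfrak m}{(1-\alpha)^2}.$$
Solve $(2\Lambda+\varepsilon\sigma)v=\sigma$. The maximum principle gives $0<v<1/\varepsilon$. Thus
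$$f:=2\Lambda v=\sigma(1-\varepsilon v)\in(0,\sigma],\qquad E(v)\le C.$$

By (1) and Lemma 4(ii), $\int\zeta^2f/v\le2E(\zeta)\le\int(1-V)\sigma$. By the arithmetic–geometric mean inequality,
$$\rho(1-V^2)v+\zeta^2f/v\ge2(1-V)\sqrt{\sigma f}\ge2(1-V)f.$$
Together these give the main estimate
$$\int(1-V)f-\int\rho(1-V^2)v\ \le\ \int(1-V)(\sigma-f)\ \le\ 2K^2\varepsilon\int\rho v.\tag{10}$$

Put
$$U=1+\delta v,\qquad W=\Big(V-\frac{\delta f}{\rho U}\Big)_+,\qquad\Delta_j=\int\rho(U^2-1)\ge2\delta\int\rho v.$$
Then $hU-\delta f\le\rho UW$ and $2m_U=2m+2\delta\int f$. In particular,
$$2m_U+\gamma\le\mathfrak m\Big(1+\frac{10\delta}{(1-\alpha)^2}\Big).$$
Since $U\ge1$, we have $\rho U^2W^2\le\rho U^2V^2-2\delta Vf+\delta^2f^2/\rho$. With (10), this gives
$$2m_U-\int\rho U^2(1-W^2)\le D_j+2K^2\varepsilon\Delta_j+C\delta^2.$$
For $\delta\le\varepsilon$ we also have $f/(\rho U)\ge(1-\varepsilon v)(1-\delta v)\ge1-2\varepsilon v$. Hence
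$$(W-\alpha+(j+1)\delta)_+\le(V-\alpha+j\delta)_++2\varepsilon\delta v.$$

Apply Lemma 5 with $\eta=0$, $u=U$, $t=\alpha-(j+1)\delta$, errors at most $\delta^2$, and
$$e=e_j:=|\Sigma|_U-A(g_U).$$
This defines $X_{j+1}$, which satisfies the first three conditions in (9). Using $\rho^{n-1}\le\rho$, we get
$$\begin{aligned}\Delta_j&\le L_{j+1}-L_j+e_j+\delta^2,\\ D_{j+1}&\le D_j+2K^2\varepsilon\Delta_j+e_j+C\delta^2,\\ Y_{j+1}&\le Y_j+\varepsilon\Delta_j+\delta^2.\end{aligned}\tag{11}$$

### Step 4: summing the errors

Suppose $X_0,\dots,X_k$ have been constructed, with $k\le J$. Each conformal factor lies between $1$ and $1+\delta/\varepsilon$. So $g_0\le g_j\le Cg_0$ on $M_j$, and
$$|\Sigma_{j+1}|\le(1+\delta/\varepsilon)^q|\Sigma_j|+\delta^2.$$
Thus $|\Sigma_k|\le C$. The isoperimetric inequality of $g_0$ gives $\operatorname{vol}_{g_0}(M_0\setminus M_k)\le C$.

For large $J$, Lemma 1 applies at each step. Together with $E(v)\le C$, it gives
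$$e_j\le2d_j+C\delta\,\operatorname{vol}_{g_0}(M_j\setminus M_{j+1})^{1/2}.$$
The sets $M_j\setminus M_{j+1}$ are disjoint. By Cauchy–Schwarz,
$$\sum_{j<k}e_j\le2d_0+2J\delta^2+C\delta\sqrt J\le\frac\gamma2+C\sqrt\delta.$$
Now sum (11) and use (8) and $L_k\le\bar L$. We find
$$\sum_{j<k}\Delta_j\le\bar L+\frac\gamma2+C\sqrt\delta,\qquad D_k\le-\frac52\gamma+C\sqrt\delta.$$
For large $J$ this gives $D_k\le-2\gamma$. So the construction continues up to $k=J$, and $Y_J\le\varepsilon(\bar L+\gamma)$.

### Step 5: the contradiction

Since $J\delta=\alpha$, we have $\beta_J^{n-1}\le\int_{\Sigma_J}\rho_J^{n-1}V_J=Y_J$. By Lemma 4(i) and (8),
$$2m_J+\gamma\ge L_J-2\beta_J\bar L>L_J-\gamma.$$
Thus $D_J\ge2m_J-L_J>-2\gamma$, contradicting (9). This proves Theorem B, and with it the inequality in Theorem A. ∎

## 7. The equality case in Theorem A

Rotationally symmetric spheres in Schwarzschild have $m_H=m$. Conversely, suppose that $\Sigma$ is strictly outer-minimizing and $m=m_H$. Scale so that $|\Sigma|=1$.

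By Theorem B, $\rho\equiv1$ maximizes $\int(\rho-h^2/\rho)$ among weights. The first variation shows that $1+h^2$ is constant. Since an outer-minimizing boundary has $h\ge0$, we get $h\equiv V$ for a constant $V\ge0$, and $2m=1-V^2$. If $V=0$, apply (Pen).

Suppose $V>0$. Fix a smooth $w$ and let $U=1+tw$. For small $|t|$, $\Sigma$ is still outer-minimizing in $g_U$. Indeed, minimizers converge to the collar as $t\to0$. By the density estimates they then lie in a thin neighbourhood of it, foliated by mean-convex parallel hypersurfaces. There the divergence theorem shows that $\Sigma$ minimizes.

Put $T=2\Lambda-V$. Theorem B for $g_U$, with weight $U^{2-q}$, gives
$$0\le2m_U-\int U^2+\int(V-tTw)^2=2t(1-V)\int w\,(T1-1)+t^2\int\big((Tw)^2-w^2\big).$$
Hence $(1-V)(T1-1)=0$ and $T^2\ge1$. It follows that $T\ge1$. For $V\ne1$, this is (1) with $v=1$. For $V=1$, it holds because $\Lambda>0$ gives $T>-1$.

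Now let $w$ be the unique minimizer of $\int(wTw-2Vw)$. Since $E(|w|)\le E(w)$, we have $w\ge0$. The equation $Tw=V$ says that $h_U=0$ for $U=1+w$. By (Cap), (2), $T\ge1$ and (7),
$$2m\ge2c-2\int\Lambda w=2E(1)+2E(w)-V\int U^2\ge1-V^2+\int(w-V)^2.$$
So $w\equiv V$ on $\Sigma$, and equality holds in (Cap). Thus $g_U$ is a Schwarzschild exterior. The function $1/U$ is $g_U$-harmonic and constant on $\Sigma$, hence radial. Therefore $g$ is also a Schwarzschild metric outside a rotationally symmetric sphere. ∎

## 8. Proof of Theorem C

We have $m\ge0$, by (Cap) or the positive mass theorem. If $\Sigma$ is empty, an enclosure is any bounded set of finite perimeter, and Lemma 2 is unchanged.

Put $h_m(s)=s^{-1}\sqrt{1-2ms^{2-n}}$. Let $\Phi$ be smooth on $[0,\infty)$, with $\Phi(0)=0$, $\inf\Phi'>0$ and
$$(n-1)\Phi'(s^{n-1})>1/h_m(s)\qquad(s\ge r_1).$$
Let $0\le\chi\le1$ be smooth with compact support. Maximize
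$$\int_{\Omega\cap M}\chi-\Phi(P(\Omega))$$
over enclosures. A maximizer $\Omega$ exists, because intersecting with a large coordinate ball does not increase perimeter. It is a bubble of curvature $\lambda=\chi/\big((n-1)\Phi'(P(\Omega))\big)$. No enclosure containing $\Omega$ has smaller perimeter. In particular, its outer boundary has area $P(\Omega)$.

Suppose $P(\Omega)=s^{n-1}$ with $s\ge r_1$. Choose a constant $b$ with $0\le\sup\lambda<b<h_m(s)$. Since $\Sigma$ is minimal, Lemma 2 gives cuts with $h<b$. Their areas tend to $s^{n-1}$, and their defects tend to $0$. Theorem B with constant weights gives
$$2m\ge s^{n-2}(1-s^2b^2)>2m,$$
which is impossible. So $P(\Omega)<r_1^{n-1}$.

Given any enclosure $\Omega'$, take $\chi=1$ on $\Omega'\cap M$. Then $\operatorname{vol}\Omega'\le\Phi(P(\Omega'))+\mathcal V(r_1)$. Taking the infimum over $\Phi$ proves the volume comparison. Expanding the integrand gives
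$$\mathcal V(r)\le\frac{r^n}n+\frac m2r^2+o(r^2),$$
so $m_{\rm iso}\le m$.

The reverse inequality is the known computation for coordinate balls $B_r$ ([FST], [GH]), which we recall. Write $g=\delta+k$, and let $a(r)$ and $b(r)$ be the Euclidean integrals over $\partial B_r$ of $\frac12\operatorname{tr}_{\partial B_r}k$ and $\frac12k(\partial_r,\partial_r)$. Then
$$P(B_r)=r^{n-1}+a+o(r),\qquad\tfrac d{dr}\operatorname{vol}B_r=r^{n-1}+a+b+o(r).$$
The definition of the ADM mass reads $(n-1)b+(n-2)a-ra'=(n-1)mr+o(r)$. Therefore
$$\operatorname{vol}B_r-\tfrac1nP(B_r)^{\frac n{n-1}}=\int^r(a+b)\,ds-\frac{ra}{n-1}+o(r^2)=\frac m2r^2+o(r^2).$$
So $m_{\rm iso}(B_r)\to m$. ∎

## 9. Zero area singularities

**Corollary D.** *The inequality $m\ge m_{\rm ZAS}(\Sigma)$ of [BJ] holds for any number of zero area singularities, without assuming the conformal conjecture.*

*Proof.* Let $(M,g)$ be admissible. Let $\varphi$ be harmonic, zero on $\Sigma$ and one at infinity. Put $k=\Lambda1=\partial_\nu\varphi/(n-2)>0$.

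Apply Theorem B to $g_U$, where $U=t+(1-t)\varphi$, with weight $\rho t^{2-q}$. The defect term is $O(t^2)$. Letting $t\to0$ gives $m-2c\ge-2\int k^2/\rho$. Take $\rho$ proportional to $k^{2/n}$ with $\int\rho^{n-1}=1$. Then
$$m-2c\ge-2\Big(\int k^{2(n-1)/n}\Big)^{n/(n-1)}.$$
The left side is the ADM mass of $\varphi^{4/(n-2)}g$. For $n=3$, the right side is the regular mass of its singularities as defined in [BJ]. This proves the inequality for singularities with a global harmonic resolution. The general case is deduced from this one in [BJ, §5.3], with no further use of the conjecture. ∎
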